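\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}

\title[A linear bound for distances between convex bodies]
{A linear bound for distances between non-symmetric convex bodies
and the sharp $MM^*$-estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For convex bodies $K,D\subset\R^n$ let
\[
d(K,D)=\inf\{\lambda>0 \mid TK+x\subset D\subset\lambda\,TK+y\},
\]
where $T$ runs over invertible linear operators and $x,y$ over $\R^n$.
We prove that
\[
d(K,D)\le(6+4\sqrt2)\,n .
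\]
Hence the diameter of the non-symmetric Banach--Mazur compactum lies between
$n$ and $12n$. The best previous upper bound was $Cn\log n$.
We also show that $K$ has a position in which
$M(K)\,M(K^\circ)\le C\log(1+d(K,B_2^n))$, and that this estimate is optimal
for every dimension and every bound on the distance to the ball.
\end{abstract}

\maketitle

\section{Introduction}

How far apart can two $n$-dimensional convex bodies be? For centrally
symmetric bodies the order of magnitude has long been known. John's theorem
\cite{J} places each of them within $\sqrt n$ of the Euclidean ball $B_2^n$,
so the Banach--Mazur distance between any two is at most $n$. The random
polytopes of Gluskin \cite{Gl} show that it can be as large as $cn$.
Throughout, $C,c,C'$ denote positive absolute constants, not necessarily the
same at each occurrence.

Without symmetry one has to allow translations, and the distance becomes
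\[
d(K,D)=\inf\{\lambda>0 \mid TK+x\subset D\subset\lambda\,TK+y,\quad
T\in GL_n,\ x,y\in\R^n\}.
\]
Write $d_K=d(K,B_2^n)$. John's theorem now gives $d_K\le n$, with equality for
the simplex, so passing through the ball yields only $d(K,D)\le n^2$. Linear
bounds are known in special cases. Lassak obtained $2n-1$ when one of the
bodies is symmetric \cite{L1} and $n+2$ when one of them is a simplex
\cite{L2}. Gordon, Litvak, Meyer and Pajor \cite{G-L-M-P} proved that any two
convex bodies have affine images with $K\subset D\subset-nK$. This gives
$d(K,D)\le n$ if $K$ is symmetric. For a general $K$, however, changing the
sign of the homothety may cost another factor $n$.

For arbitrary pairs, the asymptotic improvements on $n^2$ have come from
random rotations and the $MM^*$-estimate. If $0$ is an interior point of $K$,
let $\|\cdot\|_K$ be the gauge of $K$ and $K^\circ$ its polar. Let $M(K)$ be
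the average of $\|\cdot\|_K$ over the unit sphere, and $M^*(K)=M(K^\circ)$.
Set
\[
R(K)=\inf M(K')M^*(K'),
\]
where $K'$ runs over the affine images of $K$ having $0$ as an interior point.
For symmetric bodies, theorems of Figiel and Tomczak-Jaegermann and of Pisier
(see \cite{P}) give
\begin{equation}\label{pisier}
R(K)\le C\log(1+d_K).
\end{equation}
For general bodies Banaszczyk, Litvak, Pajor and Szarek \cite{B-L-P-S} showed
that $R(K)\le C\sqrt{d_K}$. Rudelson \cite{R} proved
$R(K)\le Cn^{1/3}\log^a n$ and deduced $d(K,D)\le Cn^{4/3}\log^{a'}n$, with
absolute exponents $a,a'$. These bounds stood until Bizeul and Klartag
\cite{B-K}, using stochastic localization, obtained $R(K)\le C\log^3n$ and
$d(K,D)\le Cn\log^4n$. Recently Bizeul \cite{B} and Paouris and Pathak
\cite{P-P} proved $R(K)\le C\log n$, and it is shown in \cite{B} that
\[
d(K,D)\le Cn\log n .
\]
Since $R(K)$ has order $\log n$ for the simplex, the remaining logarithm cannot
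be removed by improving the general bound on $MM^*$.

We use neither random rotations nor $MM^*$ to estimate the distance. The
operator will be the solution of an extremal problem, and this leads to the
optimal order.

\begin{theorem}\label{main}
For any convex bodies $K,D\subset\R^n$,
\[
d(K,D)\le(6+4\sqrt2)\,n<12n .
\]
\end{theorem}

\begin{remarks}
1. The simplex and the ball are at distance $n$, so only the constant can be
improved. It cannot be replaced by $1$ in all dimensions, since the triangle
and the regular pentagon are at distance $1+\sqrt5/2>2$ (see \cite{L-S}). We
do not know whether the largest distance is $(1+o(1))n$.

2. In \cite{B-K} and \cite{B} the bodies are compared with their centroids at
the origin. Here the translations are chosen together with the operator, and
we make no claim about the distance with prescribed centers.
\end{remarks}

Theorem \ref{main} is the case $\e=1$ of the next statement, in which a
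negative and a positive homothet of $K$ are inscribed at the same time. As
$\e\to0$ it recovers the bound $n$ of \cite{G-L-M-P}.

\begin{theorem}\label{both}
Let $K,D\subset\R^n$ be convex bodies with $0\in K$. Let $0<\e\le1$ and
$\rho=(1+\sqrt{2/\e})^2$. Then there are an invertible affine map $S$ and a
point $v$ such that
\[
v+\conv\bigl(-K,\ \rho^{-1}K\bigr)\ \subset\ S(D)\ \subset\ (1+\e)\,n\,K .
\]
\end{theorem}

We then turn to the $MM^*$-estimate itself. The bound $C\log n$ takes no
account of $d_K$, and the bound polylogarithmic in $d_K$ from
\cite[Theorem 1]{R} holds only on a subspace of proportional dimension. We
show that \eqref{pisier} is valid without any symmetry assumption, and that in
this generality it is sharp in the whole range of $d_K$.

\begin{theorem}\label{mm}
Every convex body $K\subset\R^n$ satisfies
\[
R(K)\le C\log(1+d_K).
\]
Conversely, for every $n$ and every $d\in[1,n]$ there is a convex body
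$K\subset\R^n$ with $d_K\le d$ and $R(K)\ge c\log(1+d)$.
\end{theorem}

Section 2 contains two classical inequalities for exponential densities on a
convex body. In Section 3 we prove Theorems \ref{main} and \ref{both}. We
consider the maps $S(z)=\sum f_i(z)x_i$, where $x_i\in K$ and the $f_i$ are
affine functions non-negative on $D$, and we maximize $|\det S|$ with a penalty
on $\sum f_i$. Maximizing a determinant is a classical device, used in
\cite{J}, in Lewis' lemma \cite{Le} and in \cite{G-L-M-P}. Its first order
conditions produce only a negative homothety. To get a positive one, we make a
rank one perturbation so large that the determinant changes sign. The same
feature underlies the two-sided estimates for a simplex of maximal volume
\cite{L2}. The penalty, which makes such a perturbation affordable in every
direction, is the logarithmic Laplace transform of $D$. This function also
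underlies the entropic barrier of Bubeck and Eldan \cite{B-E}. Apart from
Pr\'ekopa's theorem, the proof is elementary.

Sections 4 and 5 are independent of Sections 2 and 3. In Section 4 we deduce
from a theorem of Paouris and Pathak a bound for the mean width of contracted
sets. In Section 5 we apply it to prove Theorem \ref{mm}.

\section{Estimates for exponential densities}

Fix a convex body $D\subset\R^n$, and let $\mathcal A_+$ be the cone of affine
functions on $\R^n$ that are non-negative on $D$. In this section $\varphi$ is
an affine function, $\mu$ is the probability measure on $D$ with density
proportional to $e^{\varphi}$, and $b$ is the barycenter of $\mu$. Thus $b$ is
an interior point of $D$, and $\int f\,d\mu=f(b)$ for every affine $f$.

The first lemma is a special case of an inequality of Fradelizi \cite{F}. The
second is the usual comparison of a log-concave tail with an exponential one,
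cf.\ \cite{B-M-P}. We include the short proofs.

\begin{lemma}\label{max}
$\max_D\varphi\le\varphi(b)+n$.
\end{lemma}

\begin{proof}
After a translation and the addition of a constant, we may assume that the
maximum is attained at $0\in D$ and that $\varphi$ is linear. The sets $sD$
increase with $s>0$, and hence so does
\[
\int_{sD}e^{\varphi(z)}\,dz=s^n\int_De^{s\varphi(z)}\,dz .
\]
Its logarithmic derivative at $s=1$ equals $n+\varphi(b)$. Therefore
$n+\varphi(b)\ge0=\max_D\varphi$.
\end{proof}

\begin{lemma}\label{laplace}
If $f\in\mathcal A_+$, $f(b)=1$ and $0<t<1$, then
\[
\int e^{tf}\,d\mu\le\frac1{1-t}.
\]
\end{lemma}

\begin{proof}
By Pr\'ekopa's theorem, which says that marginals of log-concave functions are
log-concave, the function $G(s)=\mu\{f\ge s\}$ is log-concave. It satisfies
$G(0)=1$ and vanishes for large $s$, and
\[
\int_0^\infty G(s)\,ds=f(b)=1=\int_0^\infty e^{-s}\,ds .
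\]
The concave function $s+\log G(s)$ vanishes at $0$. So there is $s_0\ge0$ such
that $G(s)\ge e^{-s}$ for $0\le s<s_0$ and $G(s)\le e^{-s}$ for $s>s_0$. It
follows that
\[
\int_0^\infty e^{ts}\bigl(G(s)-e^{-s}\bigr)\,ds
=\int_0^\infty\bigl(e^{ts}-e^{ts_0}\bigr)\bigl(G(s)-e^{-s}\bigr)\,ds\le0 .
\]
Consequently
\[
\int e^{tf}\,d\mu=1+t\int_0^\infty e^{ts}G(s)\,ds
\le1+\frac t{1-t}=\frac1{1-t}. \qedhere
\]
\end{proof}

\section{Proof of the distance estimates}

For an affine map $S:\R^n\to\R^n$ we denote by $\det S$ the determinant of its
linear part. Call a pair $(S,\zeta)$ \emph{admissible} if
\begin{equation}\label{adm}
S(z)=\sum_{i=1}^Nf_i(z)\,x_i,\qquad \zeta(z)=\sum_{i=1}^Nf_i(z)
\end{equation}
for some $N$, some $x_i\in K$ and some $f_i\in\mathcal A_+$. The admissible
pairs form a convex cone in a finite-dimensional space. Fix $\e\in(0,1]$ and
define
\[
\Phi(S,\zeta)=|\det S|\cdot\Bigl(\int_De^{\zeta(z)/\e}\,dz\Bigr)^{-\e}.
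\]

\begin{lemma}\label{exist}
The function $\Phi$ attains its maximum on the cone of admissible pairs, and
this maximum is positive.
\end{lemma}

\begin{proof}
Let $z_0$ be the centroid of $D$. Since $z_0$ is an interior point, every
non-zero $f\in\mathcal A_+$ has $f(z_0)>0$, and the set
$\{f\in\mathcal A_+\mid f(z_0)=1\}$ is compact. Hence
\[
\mathcal B=\conv\bigl\{(f(\cdot)\,x,\ f)\ \big|\ x\in K,\ f\in\mathcal A_+,\
f(z_0)=1\bigr\}
\]
is compact, and the admissible pairs are exactly the pairs $(sS,s\zeta)$ with
$s\ge0$ and $(S,\zeta)\in\mathcal B$. On $\mathcal B$ we have $\zeta(z_0)=1$,
so Jensen's inequality gives
\[
\Phi(sS,s\zeta)\le s^ne^{-s}\,|\det S|\,\vol(D)^{-\e}.
\]
The right side tends to $0$ as $s\to\infty$, uniformly on $\mathcal B$. As
$\Phi$ is continuous, its maximum is attained.

To see that the maximum is positive, take in \eqref{adm} linearly independent
points $x_1,\dots,x_n\in K$, and let $f_i$ be the $i$-th coordinate function
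plus a large constant. Then $\det S\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{both}]
Let $(S,\zeta)$ be a maximizer of $\Phi$. By Lemma \ref{exist} the linear part
$L$ of $S$ is invertible. Let $\mu$ be the probability measure on $D$ with
density proportional to $e^{\zeta/\e}$, let $b$ be its barycenter, and put
$v=S(b)$.

We begin with the outer inclusion. The function
\[
s\mapsto\log\Phi(sS,s\zeta)
=n\log s+\log|\det S|-\e\log\int_De^{s\zeta(z)/\e}\,dz
\]
has a maximum at $s=1$. Differentiating, we get $\zeta(b)=n$. Lemma \ref{max}
with $\varphi=\zeta/\e$ then shows that $\zeta\le(1+\e)n$ on $D$. For $z\in D$
the coefficients $f_i(z)$ in \eqref{adm} are non-negative and add up to
$\zeta(z)$. Since $K$ is convex and contains $0$,
\[
S(z)\in\zeta(z)K\subset(1+\e)\,n\,K .
\]

For the inner inclusion, fix $x\in K$. Take any $f\in\mathcal A_+$ with
$f(b)=1$, write it as $f(z)=1+\pr{z-b}{y}$, and put
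\[
r=\pr{L^{-1}x}{y}.
\]
For $0<t<1$ the pair
\[
S_t(z)=S(z)+\e t\,f(z)\,x,\qquad\zeta_t=\zeta+\e t\,f
\]
is admissible. The linear part of $S_t$ is $z\mapsto Lz+\e t\pr zy\,x$, a rank
one perturbation of $L$. Therefore
\[
\det S_t=(1+\e tr)\det S,\qquad
\int_De^{\zeta_t/\e}\,dz=\int e^{tf}\,d\mu\cdot\int_De^{\zeta/\e}\,dz .
\]
Now we use the inequality $\Phi(S_t,\zeta_t)\le\Phi(S,\zeta)$, Lemma
\ref{laplace} and Bernoulli's inequality, in this order:
\begin{equation}\label{key}
|1+\e tr|\le\Bigl(\int e^{tf}\,d\mu\Bigr)^{\e}
\le\Bigl(1+\frac t{1-t}\Bigr)^{\e}\le1+\frac{\e t}{1-t}.
\end{equation}
Because of the absolute value, \eqref{key} bounds $r$ from both sides:
\[
-\frac2{\e t}-\frac1{1-t}\ \le\ r\ \le\ \frac1{1-t}\qquad(0<t<1).
\]
On the right let $t\to0$. On the left take $t=\sigma/(1+\sigma)$, where
$\sigma=\sqrt{2/\e}$. We obtain
\[
-\rho=-(1+\sigma)^2\le r\le1,
\]
that is,
\begin{equation}\label{signs}
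f(b-L^{-1}x)=1-r\ge0,\qquad f(b+\rho^{-1}L^{-1}x)=1+r/\rho\ge0 .
\end{equation}

Since $b$ is an interior point of $D$, every non-zero function in
$\mathcal A_+$ is a positive multiple of one with $f(b)=1$. By the separation
theorem, a point at which all these functions are non-negative belongs to $D$.
So \eqref{signs} shows that $b-L^{-1}x$ and $b+\rho^{-1}L^{-1}x$ lie in $D$.
Their images under $S$ are $v-x$ and $v+\rho^{-1}x$. As $x\in K$ was arbitrary
and $S(D)$ is convex, the inner inclusion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Translate $K$ so that $0\in K$, and apply Theorem \ref{both} with $\e=1$. Then
$\rho=3+2\sqrt2$ and
\[
v+\rho^{-1}K\subset S(D)\subset2nK .
\]
Applying $S^{-1}$, we get $d(K,D)\le2\rho n=(6+4\sqrt2)\,n$.
\end{proof}

\section{$M^*$-estimates for contractions}

Let $g$ be a standard Gaussian vector in $\R^n$. For a non-empty compact set
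$V$ put
\[
h_V(y)=\max_{x\in V}\pr xy,\qquad w(V)=\E\,h_V(g).
\]
The quantity $w(V)$ does not change when $V$ is translated. For a convex body
$K$ with $0$ in its interior let $\ell(K)=\E\|g\|_K=w(K^\circ)$. Integration in
polar coordinates gives
\begin{equation}\label{polar}
cn\,M(K)M^*(K)\le\ell(K)\,w(K)\le n\,M(K)M^*(K).
\end{equation}

We need four standard facts about Gaussian vectors; see
\cite[Chapters 1 and 3]{L-T}.
\begin{itemize}
\item[(a)] If $Q$ is a linear operator with $\|Q\|\le1$, then $w(QV)\le w(V)$.
\item[(b)] (Sudakov's inequality.) An $s$-separated subset of $V$ has at most
$\exp(Cw(V)^2/s^2)$ points.
\item[(c)] If $F_1,\dots,F_N$ are $r$-Lipschitz functions on $\R^n$, then, by
Gaussian concentration,
$\E\max_jF_j(g)\le\max_j\E F_j(g)+Cr\sqrt{\log N}$.
\item[(d)] For every norm, the mean of $\|g\|$ is at most $C$ times its median.
\end{itemize}

The main input is the following theorem of Paouris and Pathak. It is the
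estimate for the truncations of a body and of its polar stated in
\cite[Section 1.4]{P-P}, with their body of volume one divided by $\sqrt n$.

\begin{theorem}[\cite{P-P}]\label{pp}
Every convex body in $\R^n$ has an affine image $K$, with $0$ in its interior,
such that both $V=K$ and $V=K^\circ$ satisfy
\begin{equation}\label{local}
w\bigl(V\cap(x+rB_2^n)\bigr)\le C\sqrt{n\log(er)}
\qquad\text{for all }x\in V,\ r\ge1 .
\end{equation}
\end{theorem}

As noted in \cite{P-P}, this bounds the mean width in terms of the circumradius
of the body in that particular position. To get a bound in terms of $d_K$ we
shall have to change the position. The next lemma shows that after a
contraction only the radius of the image matters.

\begin{lemma}\label{contr}
Let $V$ be a convex body satisfying \eqref{local}, and let $W\subset V$ be
non-empty and compact. Suppose that $\|Q\|\le1$ and $QW\subset rB_2^n$, where
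$r\ge1$. Then
\[
w(QW)\le C'\sqrt{n\log(er)} .
\]
\end{lemma}

\begin{proof}
Let $N(s)$ be the least number of balls of radius $s$ with centers in $V$ that
cover $V$. For $x\in V$ and $s\ge1$, the balls of radius $s$ around the points
of a maximal $s$-separated subset of $V\cap(x+2sB_2^n)$ cover this set. Hence
(b) and \eqref{local} give
\[
\log N(s)\le\log N(2s)+Cn\,\frac{\log(2es)}{s^2}.
\]
Since $N(s)=1$ for large $s$, summation over $s=2^jr$, $j\ge0$, yields
\[
\log N(r)\le Cn\,\frac{\log(er)}{r^2}.
\]
Take a covering of $V$ by $N(r)$ such balls of radius $r$, and let $W_j$ be
their non-empty intersections with $W$. Each function $h_{QW_j}$ is
$r$-Lipschitz, because $QW_j\subset rB_2^n$. By (a) and \eqref{local}, its
Gaussian mean is at most $w(W_j)\le C\sqrt{n\log(er)}$. Since
$h_{QW}=\max_jh_{QW_j}$, fact (c) gives
\[
w(QW)\le C\sqrt{n\log(er)}+Cr\sqrt{\log N(r)}\le C'\sqrt{n\log(er)}. \qedhere
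\]
\end{proof}

\section{Proof of the $MM^*$-estimates}

For the upper bound we combine the position of Theorem \ref{pp} with the one
that realizes $d_K$. The idea of mixing two positions, and of averaging two
centers, is taken from \cite{R}.

\begin{proof}[Proof of the upper bound in Theorem \ref{mm}]
Let $K$ be in the position given by Theorem \ref{pp}, and put $d=2d_K$. There
are a positive definite operator $A$ and points $u,u'$ such that
\[
u+AB_2^n\subset K\subset u'+d\,AB_2^n .
\]
Since $0\in K$, we have
\begin{equation}\label{out}
K\subset K-K\subset2d\,AB_2^n .
\end{equation}
The body $K_1=K-u/2=\frac12K+\frac12(K-u)$ contains both $\frac12K$ and
$\frac12AB_2^n$. Therefore
\begin{equation}\label{in}
K_1^\circ\subset2W,\qquad\text{where }W=K^\circ\cap A^{-1}B_2^n .
\end{equation}

Choose an orthonormal basis in which $A=\operatorname{diag}(a_1,\dots,a_n)$.
Let $p_i$ be the point of the interval $[a_i,da_i]$ nearest to $1$, and let
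$P=\operatorname{diag}(p_1,\dots,p_n)$. Thus
\begin{equation}\label{clamp}
a_i\le p_i\le da_i,\qquad p_i=a_i\ \text{ if }p_i>1,\qquad
p_i=da_i\ \text{ if }p_i<1 .
\end{equation}
We claim that $K'=P^{-1}K_1$ is the required position.

Write $P=P_1+P_2$, where $P_1$ retains the diagonal entries of $P$ that are at
most $1$ and $P_2$ retains the others. Then $\|P_1\|\le1$, and \eqref{clamp}
gives $P_1W\subset dB_2^n$ and $P_2W\subset B_2^n$. By \eqref{in} and Lemma
\ref{contr} with $V=K^\circ$,
\[
\ell(K')=w(PK_1^\circ)\le2w(P_1W)+2w(P_2W)\le C\sqrt{n\log(ed)} .
\]

In the same way write $P^{-1}=Q_1+Q_2$, where $Q_1$ retains the diagonal
entries of $P^{-1}$ that are at most $1$. Then $\|Q_1\|\le1$, while \eqref{out}
and \eqref{clamp} give $Q_1K\subset2dB_2^n$ and $Q_2K\subset2B_2^n$. By Lemma
\ref{contr}, with $K$ in the roles of both $V$ and $W$,
\[
w(K')=w(P^{-1}K)\le w(Q_1K)+w(Q_2K)\le C\sqrt{n\log(ed)} .
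\]
Multiplying the two estimates and using \eqref{polar}, we get
$R(K)\le C\log(1+d_K)$.
\end{proof}

The lower bound rests on the following estimate from \cite{B-L-P-S}: every
simplex $\Delta'\subset\R^k$ with $0$ in its interior satisfies
\begin{equation}\label{simplex}
\ell(\Delta')\,w(\Delta')\ge ck\log k .
\end{equation}
We show that it survives the passage to an $\ell_2$-sum of simplices.

\begin{proof}[Proof of the lower bound in Theorem \ref{mm}]
Since $R(K)\ge1$ for every $K$, we may assume that $d\ge2$. Put
$k=\lfloor d\rfloor$ and $m=\lfloor n/k\rfloor$, so that $mk\ge n/2$. Let
$\Delta$ be a regular simplex with $B_2^k\subset\Delta\subset kB_2^k$. Write
the points of $\R^n$ as $x=(x_0,x_1,\dots,x_m)$, where $x_0\in\R^{n-mk}$ and
$x_1,\dots,x_m\in\R^k$, and define
\[
K=\Bigl\{x\ \Big|\ |x_0|^2+\sum_{j=1}^m\|x_j\|_\Delta^2\le1\Bigr\}.
\]
Then $B_2^n\subset K\subset kB_2^n$, so $d_K\le d$. Also
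$h_K(y)^2=|y_0|^2+\sum_{j=1}^mh_\Delta(y_j)^2$.

Consider any position $K'=T^{-1}(K-z)$, where $T\in GL_n$ and $z$ is an
interior point of $K$. The Gaussian vectors $X=Tg$ and $Y=(T^*)^{-1}g$ have
covariance matrices $\Sigma=TT^*$ and $\Sigma^{-1}$. Put
\[
\lambda=\ell(K')=\E\|X\|_{K-z},\qquad
\beta_j=\E\,h_\Delta(Y_j)\quad(1\le j\le m).
\]
By Jensen's inequality,
\begin{equation}\label{beta}
w(K')=\E\,h_K(Y)\ge\Bigl(\sum_{j=1}^m\beta_j^2\Bigr)^{1/2}.
\end{equation}
The diagonal blocks of a positive definite matrix satisfy
$(\Sigma^{-1})_{jj}\ge(\Sigma_{jj})^{-1}$. Thus $Y_j$ is distributed as the sum
of a centered Gaussian vector with covariance $(\Sigma_{jj})^{-1}$ and an
independent centered vector. Another application of Jensen's inequality gives
\begin{equation}\label{block}
\beta_j\ge w\bigl(\Sigma_{jj}^{-1/2}\Delta\bigr).
\end{equation}

Next, let $\xi_j=\|z_j+X_j/(10\lambda)\|_\Delta$. This random variable has no
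atoms, so we can choose $\alpha_j>0$ with $\Prob(\xi_j\le\alpha_j)=0.8$. By
Markov's inequality the event $\Omega=\{z+X/(10\lambda)\in K\}$ has probability
at least $0.9$. On this event $\sum_j\xi_j^2\le1$, and hence
\begin{equation}\label{alpha}
1\ge\sum_{j=1}^m\alpha_j^2\,\Prob\bigl(\Omega\cap\{\xi_j>\alpha_j\}\bigr)
\ge0.1\sum_{j=1}^m\alpha_j^2 .
\end{equation}

Consider the simplex $\Delta_j=\Sigma_{jj}^{-1/2}(\alpha_j\Delta-z_j)$. By the
choice of $\alpha_j$, the set $10\lambda\Delta_j$ has standard Gaussian measure
$0.8$ in $\R^k$. So the symmetric convex set
$10\lambda(\Delta_j\cap-\Delta_j)$ has measure at least $0.6$. In particular
$0$ is an interior point of $\Delta_j$, and by (d)
\[
\ell(\Delta_j)\le\ell(\Delta_j\cap-\Delta_j)\le C\lambda .
\]
By \eqref{block} we also have $w(\Delta_j)\le\alpha_j\beta_j$. Thus
\eqref{simplex} gives $ck\log k\le C\lambda\,\alpha_j\beta_j$ for each $j$. Sum
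over $j$, and use the Cauchy--Schwarz inequality together with \eqref{beta} and
\eqref{alpha}:
\[
c\,mk\log k\le C\lambda\sum_{j=1}^m\alpha_j\beta_j\le C'\,\ell(K')\,w(K').
\]
Since $mk\ge n/2$ and the position $K'$ was arbitrary, \eqref{polar} yields
$R(K)\ge c\log k\ge c'\log(1+d)$.
\end{proof}

\end{document}
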